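\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\sfl}{\operatorname{sf}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\m}{\mathfrak m}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}

\begin{document}

\title{Positive scalar curvature at infinity and the image of the Baum--Connes assembly map}
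\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let a countable group act properly by spin isometries on a complete spin manifold whose scalar curvature is uniformly positive outside a cocompact set. We prove that the higher index of the Dirac operator lies in the image of the Baum--Connes assembly map. No hypothesis on the group is needed. In particular, this holds for the secondary index class of any two metrics of positive scalar curvature on a closed spin manifold, which answers questions of Xie and Yu. We deduce that the Atiyah--Patodi--Singer and Cheeger--Gromov rho invariants of such metrics vanish for all torsion-free groups. The main tool is a group-invariant deformation of Riemannian metrics.
\end{abstract}

\section{Introduction}

Rosenberg \cite{Ro} refined the Lichnerowicz obstruction to positive scalar curvature to a class in the $K$-theory of a group $C^*$-algebra. This connected the subject with the assembly map
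\[ \mu\colon K_*^\Gamma(\underline E\Gamma)\to K_*(C^*\Gamma) \]
of Baum and Connes \cite{BCH}. Gromov and Lawson \cite{GL83} defined an index for complete manifolds with uniformly positive scalar curvature near infinity, and Bunke \cite{Bu} developed its $C^*$-algebraic version. The basic example is $N\times\R$, with a metric that joins two metrics $g_0,g_1$ of positive scalar curvature on a closed spin manifold $N$. For a $\Gamma$-cover of $N$, its index $\Ind_\Gamma(g_0,g_1)$ obstructs joining $g_0$ to $g_1$ through such metrics.

The higher index of a closed manifold lies in the image of $\mu$ by construction. In the noncompact case there is no such construction. Xie and Yu \cite{XY14} applied their relative higher index theorem to the case where $\Gamma=\pi_1N$ and $g_1$ is the image of $g_0$ under a spin diffeomorphism $\Psi$. They proved that $\Ind_\Gamma(g_0,g_1)$ lies in the image of the assembly map once $\Gamma$ is enlarged to $\Gamma\rtimes_\Psi\mathbb Z$. For $\Gamma$ itself they needed either that $\Psi$ acts trivially on $\Gamma$, or that it acts trivially on $K$-theory and the strong Novikov conjecture holds. They asked whether the conclusion holds for every $\Psi$, and for every pair of metrics. In \cite{XY19} they posed the question for all proper actions.

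Surjectivity of $\mu$ would settle these questions, but it fails in general. For the maximal algebra it fails for infinite torsion-free groups with property (T), and a counterexample for the reduced algebra is given in \cite{O2}. There has been recent progress on the consequences of \emph{injectivity}. OpenAI \cite{O1} proved that closed oriented manifolds of positive scalar curvature are rationally inessential. Ma, Wang, Xie, Yu and Zhu \cite{MWXYZ} then proved that in the spin case the Dirac class vanishes in $KO_*^\Gamma(\underline E\Gamma)$. Those results concern the primary invariant of a closed manifold. Our main theorem is the counterpart for secondary invariants.

\begin{thma}
Let a countable group $\Gamma$ act properly by spin isometries on a complete spin manifold $X$. Suppose that the scalar curvature has a positive lower bound outside a cocompact subset. Then the higher index $\Ind(D)$ of the Dirac operator lies in the image of the Baum--Connes assembly map. This holds in real and complex $K$-theory, for both the maximal and the reduced group $C^*$-algebra.
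\end{thma}

Thus all three questions have affirmative answers. As an application, we remove the Baum--Connes hypothesis from the theorems of Piazza and Schick \cite{PS} on the vanishing of the Atiyah--Patodi--Singer and Cheeger--Gromov rho invariants in positive scalar curvature (Corollary \ref{cor:rho}).

The geometric input needs no spin structure. Write $\kappa_g$ for scalar curvature. The \emph{singular set} of an action consists of the points $x$ fixed by some $\gamma$ with $d\gamma_x\ne\mathrm{id}$.

\begin{thmb}
Let $\Gamma$ act properly, cocompactly and isometrically on $(M,g)$, with singular set empty or of codimension at least three. For every $\epsilon>0$ there are a path of invariant metrics $g_t\ge g$, $0\le t\le1$, starting at $g$, and an equivariant $C^1$ map $\Phi$ from $M$ to the unit sphere of $\ell^2(\Gamma)$, such that
\[ -4\Delta_{g_t}+\kappa_{g_t}\ge\kappa_g-\epsilon,\qquad
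-4\Delta_{g_1}+\kappa_{g_1}\ge\kappa_g-\epsilon+\epsilon^{-1}|d\Phi|_{g_1} \]
as quadratic forms on invariant functions.
\end{thmb}

Theorem B builds on a central idea of \cite{O1}, also used in \cite{MWXYZ}. One stretches the metric along solutions of prescribed curvature equations. The losses in scalar curvature telescope against the trace of the inverse metric, so the total loss is only logarithmic in the number of functions treated. In those papers the functions are treated one after another, which destroys invariance under $\Gamma$, and the construction is run in families over a parameter space. For secondary invariants we need a single invariant metric. The new step is to stretch at bounded speed on one small patch at a time, choosing the patches so that the cutoff errors cancel. Our equation also borrows the barrier from Gromov's $\mu$-bubbles \cite{Gr} and a gradient term like that of spacetime harmonic functions \cite{HKK}. Theorem A then follows from the infinite-dimensional Bott periodicity of Higson, Kasparov and Trout \cite{HKT}.

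Section \ref{sec:pre} collects background. Section \ref{sec:dirac} reduces Theorem A to cocompact actions with small singular set, and Section \ref{sec:assembly} deduces it from Theorem B. Section \ref{sec:deform} proves Theorem B, and Section \ref{sec:app} contains the applications.

\section{Preliminaries}\label{sec:pre}

We work with real $C^*$-algebras and full crossed products, and suppress degrees in $K$-theory. The other cases of Theorem A follow by complexifying and by mapping to the reduced algebra. Invariant quantities are integrated over the quotient by $\Gamma$.

\subsection{Weighted scalar curvature}

Fix a smooth positive measure $\m$. For a metric $g$, write $\m=e^{-\phi}dV_g$ and, following Perelman \cite{Pe}, put
\[ S(g)=\kappa_g+2\Delta_g\phi-|d\phi|_g^2,\qquad \Ric_\phi=\Ric+\nabla^2\phi. \]
We write $\dv$ for the divergence with respect to $\m$. On vector fields it does not depend on $g$. We use three standard identities:
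\begin{gather}
\int(4|dw|^2+\kappa_gw^2)\,dV_g=\int(4|d\varphi|^2+S(g)\varphi^2)\,d\m,\qquad w=e^{-\phi/2}\varphi,\label{eq:form}\\
\dv(\nabla_VV)=V(\dv V)+\tr(\nabla V)^2+\Ric_\phi(V,V),\label{eq:bochner}\\
\dot S=\dv\dv\dot g-\langle\dot g,\Ric_\phi\rangle .\label{eq:var}
\end{gather}
Here $\tr(\nabla V)^2$ is the trace of the square of the endomorphism $\nabla V$, and \eqref{eq:var} is the variation with $\m$ fixed.

\subsection{Bott periodicity and the assembly map}

Assume that $\Gamma$ is infinite, since $\mu$ is bijective for finite groups. Let $\cA$ be the algebra of \cite{HKT} for the Euclidean space $\R[\Gamma]\subset\ell^2(\Gamma)$. It is the direct limit of the algebras $C_0(\R)\widehat\otimes C_0(V,\mathrm{Cliff}\,V)$ over finite-dimensional subspaces $V$. We regard it as an ungraded $\Gamma$-algebra.

For $v\in V$, the function $t\widehat\otimes1+1\widehat\otimes(y-v)$ of $(t,y)\in\R\times V$ defines an unbounded self-adjoint multiplier $B_v$ of $\cA$ with resolvents in $\cA$. Its square is central, and $\gamma(B_v)=B_{\gamma v}$. The difference $B_v-B_w$ is bounded, is linear in $v-w$, and has square $|v-w|^2$. Define $\beta\colon C_0(\R)\to\cA$ by $\beta(h)=h(B_0)$. We use the following results.
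\begin{enumerate}
\item[(a)] The map $\beta$ induces an isomorphism on the $K$-theory of crossed products by $\Gamma$, and by every subgroup \cite{HKT,HK}.
\item[(b)] An equivariant homomorphism that induces isomorphisms on the $K$-theory of crossed products by all finite subgroups induces an isomorphism on $K_*^\Gamma(\underline E\Gamma;\,\cdot\,)$ \cite{CEO}.
\item[(c)] The assembly map with coefficients in a proper $\Gamma$-algebra is bijective \cite{GHT,CEM}.
\end{enumerate}
Each says that a natural map is bijective in all degrees, so the real versions follow from the complex ones \cite{Sch}.

For $R>0$, let $\cJ_R\subset\cA$ be the ideal generated by all $h(B_v)$ with $|v|=R$ and $h$ even and supported in $(-R/2,R/2)$. In $\cA/\cJ_R$ we have $B_v^2\ge R^2/4$ whenever $|v|=R$.

\begin{lemma}\label{lem:criterion}
Let $x\in K_*(C_0(\R)\rtimes\Gamma)\cong K_{*+1}(C^*\Gamma)$. If $\beta_*x$ maps to zero in $K_*((\cA/\cJ_R)\rtimes\Gamma)$, then $x$ lies in the image of the assembly map.
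\end{lemma}

\begin{proof}
The even functions of the $B_v$ generate a central subalgebra $C_0(\Omega)$, and each $|B_v|$ is a continuous function on $\Omega$. The triangle inequality in irreducible representations gives $|B_v|+|B_w|\ge|v-w|$. Let $O_v=\{|B_v|<R/2\}$ and $O=\bigcup_{|v|=R}O_v$, so that $\cJ_R=C_0(O)\cA$. If $\gamma O_v$ meets $O_w$, then $|\gamma v-w|<R$. This holds for only finitely many $\gamma$, because $|\gamma v-w|\to\sqrt2R$ as $\gamma\to\infty$. So $\Gamma$ acts properly on $O$, and $\cJ_R$ is proper.

By exactness of full crossed products, $\beta_*x$ comes from $\cJ_R\rtimes\Gamma$. By (c) it lies in the image of assembly with coefficients in $\cA$. By (a) and (b), $\beta_*$ is bijective on both sides of the assembly map, and the lemma follows.
\end{proof}

\section{Dirac operators and their higher index classes}\label{sec:dirac}

\subsection{Families with invertible endpoints}

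Dirac operators are Clifford-linear. For a $\Gamma$-algebra $A$, they act on the Hilbert $A\rtimes\Gamma$-module obtained by completing the compactly supported $A$-valued spinors. A representation of $A\rtimes\Gamma$ on $\mathcal H$ turns this module into the space of invariant $\mathcal H$-valued spinors that are square integrable over the quotient. Lower bounds may be checked on these spaces, where Kato's inequality $|\nabla\sigma|\ge|d|\sigma||$ applies. A Dirac operator with potential whose Weitzenb\"ock term is uniformly positive outside a cocompact set is Fredholm. Its index is homotopy invariant and vanishes if the operator is invertible \cite{Bu,Guo}.

Let $e$ be an extra odd Clifford generator with $e=e^*$ and $e^2=1$. A family $T_s=T+se$, $|s|\le s_0$, of such operators which is invertible at $s=\pm s_0$ has an index over $C_0(-s_0,s_0)\otimes(A\rtimes\Gamma)$. Bott periodicity identifies it with a class
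\[ \sfl(T)\in K_*(A\rtimes\Gamma). \]
This class is invariant under homotopies that keep the endpoints invertible. It vanishes if every $T_s$ is invertible, and $\sfl(D)=\Ind(D)$.

Let $\cW$ be a graded equivariant bundle with metric connection, and let $\Pi$ be an invariant odd self-adjoint endomorphism of $\cW$. In an orthonormal frame with Clifford multiplications $c_a$,
\[ (D_\cW+\Pi)^2=\nabla^*\nabla+\tfrac14\kappa_g+\mathcal R_g,\qquad
\mathcal R_g=\sum_{a<b}c_ac_bR^\cW_{ab}+\sum_ac_a\nabla_a\Pi+\Pi^2 . \]
Let $\Theta(x)$ be the lowest eigenvalue of $\mathcal R_g$ at $x$.

\begin{lemma}\label{lem:mono}
If $g'\ge g$, then $\mathcal R_{g'}\ge\Theta$.
\end{lemma}

\begin{proof}
Choose a $g$-orthonormal frame that becomes $g'$-orthonormal after multiplication by numbers $s_a\in(0,1]$. Then $\mathcal R_{g'}$ is obtained from $\mathcal R_g$ by replacing $c_a$ with $s_ac_a$. This expression is affine in each $s_a$, so it is a convex combination of its values at $s_a=\pm1$. These values are images of $\mathcal R_g$ under $*$-automorphisms.
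\end{proof}

\begin{definition}
An operator $T=D_\cW+\Pi-\lambda e$ on a cocompact spin $\Gamma$-manifold, with $\lambda$ an invariant Lipschitz function, is \emph{admissible} if for some invariant measure $\m$ and some $s_0>0$ the function
\[ w_s=\tfrac14S(g)+\Theta+(s-\lambda)^2-|d\lambda| \]
has a positive lower bound for $s=\pm s_0$.
\end{definition}

By Kato's inequality and \eqref{eq:form}, $\|T_s\sigma\|^2\ge\int w_s|\sigma|^2$. So $\sfl(T)$ is defined.

\subsection{Reduction to cocompact actions}

The next step replaces the ends of $X$ by a domain wall, in the spirit of \cite{F}.

\begin{proposition}\label{prop:wall}
In the setting of Theorem A, $\Ind(D)=\sfl(D_M-\lambda e)$ for an admissible operator on a cocompact manifold $M$, with $\m=dV_g$.
\end{proposition}

\begin{proof}
Suppose $\kappa_g\ge\kappa_0>0$ outside a closed invariant cocompact set $K$. Choose $s_0>0$ with $\kappa_g+4s_0^2\ge\kappa_0$ everywhere. The solution of
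\[ y'=\kappa_0/8+(y-s_0)_+^2,\qquad y(0)=0, \]
blows up at a finite time $R$. Put $y=\infty$ from then on, and let $\lambda_r=\min(y(d(\cdot,K)),r)$ for $r\ge0$. Then
\[ \tfrac14\kappa_g+(s-\lambda_r)^2-|d\lambda_r|\ge\kappa_0/8 \]
outside $K$ for all $|s|\le s_0$, and everywhere for $s=\pm s_0$. Hence $\sfl(D-\lambda_re)$ is independent of $r$ and equals $\Ind(D)$.

Let $X'$ be an invariant cocompact smooth domain containing the $(R+2)$-neighborhood of $K$. Let $M$ be its double, with an invariant metric extending that of $X'$. Extend $\lambda=\lambda_r$ by the constant $r$. For large $r$, the operator $D_M-\lambda e$ is admissible.

To compare the two classes, form the direct sum of the family on $X$ and the negative of the family on $M$. Add the potential $z\xi\iota$, $0\le z\le s_0$. Here $\iota$ interchanges the two copies of the spinors over $X'$, and $\xi$ is an invariant $1$-Lipschitz cutoff that equals $1$ for $d(\cdot,K)\le R$ and $0$ for $d(\cdot,K)\ge R+1$. This adds at least $z^2\xi^2-z|d\xi|$ to the Weitzenb\"ock term. For large $r$, the term $(s-\lambda)^2$ dominates $z|d\xi|$. So the endpoints stay invertible, and for $z=s_0$ the whole family is invertible. The two classes therefore agree.
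\end{proof}

\subsection{Raising the codimension of the singular set}

This subsection is not needed for free actions. It uses the vector bundle modification of Baum and Douglas \cite{BD}.

\begin{proposition}\label{prop:thom}
For the operator of Proposition \ref{prop:wall}, there is an admissible operator with the same class on a manifold whose singular set has codimension at least three.
\end{proposition}

\begin{proof}
Let $F=TM^{\oplus8}$, an equivariant spin bundle of rank $k$. Give $S^k=\R^k\cup\{\infty\}$ a rotation-invariant metric that is Euclidean on the unit ball. Represent the Bott class by a $\mathrm{Spin}(k)$-equivariant graded bundle $\cW$ with connection and an odd endomorphism $\Pi_0$, chosen as follows. Over the unit ball, $\cW$ is the flat bundle of spin modules and $\Pi_0=\sum v_i\hat c_i$, where the $\hat c_i$ are anticommuting self-adjoint involutions. Elsewhere $\Pi_0^2\ge1$.

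Let $E\to M$ be the associated sphere bundle with its connection metric. Its singular set has codimension at least nine. Consider $T=D_{E,\cW}+t\Pi_0-\lambda e$ for large $t$. Constants $C$ below do not depend on $t$.

\emph{The class.} The fibers are totally geodesic, so
\[ D_{E,\cW}+t\Pi_0=D^h+Q_t+O. \]
Here $Q_t$ is the vertical operator, $D^h$ is the horizontal Dirac operator, and these two anticommute. The term $O$ is Clifford multiplication by the curvature of the fibration, and $|O|\le C\min(|v|,1)$; see \cite[Chapter 10]{BGV}.

By the standard localization for Witten deformations \cite{Zh}, $Q_t$ has a one-dimensional kernel, which concentrates at $v=0$, and $Q_t^2\ge t$ on its complement. We choose the grading so that the kernel is even. The group $\mathrm{Spin}(k)$ acts trivially on it. Hence $T_s-O$ is the direct sum of the given family on $M$ and a family with square at least $t$. The operator $O$ is bounded, and its restriction to the first summand tends to zero in norm. So $\|O(T_s-O)^{-1}\|\to0$ for $s=\pm s_0$, and adding $O$ does not change the class.

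\emph{Admissibility.} For $|v|\le1$ we have
\[ \mathcal R_g=t^2|v|^2+t\sum_ic_i\hat c_i+\mathcal R', \]
where $c_i$ is vertical Clifford multiplication. The term $\mathcal R'$ is a bounded combination of products $c_ac_b\hat c_i\hat c_j$, with $a,b$ horizontal and $i\ne j$. The $c_i\hat c_i$ are commuting involutions, so the middle term has lowest eigenvalue $-tk$ and gap $2t$. Since $c_ac_b\hat c_i\hat c_j$ anticommutes with $c_i\hat c_i$, the compression of $\mathcal R'$ to the lowest eigenspace is zero. Thus $\Theta\ge t^2|v|^2-tk-C/t$. Also $\kappa_E\ge\kappa_M-C|v|^2$ there, by O'Neill's formula. For $|v|\ge1$ we have $\Theta\ge t^2-Ct$.

We can therefore choose a smooth radial function $P_t\le\Theta+\frac14(\kappa_E-\kappa_M)$ that equals $(t^2-C)|v|^2-tk-C/t$ for $|v|\le\frac12$ and is at least $t^2/5$ elsewhere. On $\R^k$ one has $-\Delta+a^2|v|^2\ge ka$. Localize with cutoffs that vary in $\frac14\le|v|\le\frac12$, and absorb the localization error into $C|v|^2$. This shows that $-\Delta+P_t\ge-C/t$ on $S^k$.

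Let $e^{-\phi/2}$ be the ground state of $-\Delta+P_t$. It is radial, so it defines a function on $E$. For $\m=e^{-\phi}dV_E$ we obtain $\frac14S+\Theta\ge\frac14\kappa_M-C/t$. Hence $T$ is admissible for large $t$.
\end{proof}

\section{Higher index classes and the assembly map}\label{sec:assembly}

We use the following weighted form of Theorem B, proved in Section \ref{sec:deform}. Theorem B is the case $\m=dV_g$. The norm $|d\Phi|$ is the Hilbert--Schmidt norm.

\begin{theorem}\label{thm:deform}
For any invariant measure $\m$, Theorem B holds with $S(g)$ in place of $\kappa_g$ on the right-hand sides. Locally, $\Phi$ takes values in finite-dimensional subspaces of $\R[\Gamma]$.
\end{theorem}

\begin{proof}[Proof of Theorem A]
By Section \ref{sec:dirac}, $\Ind(D)=\sfl(T)$ for an admissible operator $T=D_\cW+\Pi-\lambda e$ on a manifold $M$ to which Theorem \ref{thm:deform} applies. Let $n=\dim M$. Choose $R$ with $w_s+R^2/4\ge1$ for all $|s|\le s_0$. Then choose $\epsilon\le1$ with $\epsilon\le w_{\pm s_0}$ and $4\epsilon\sqrt nR\le1$. Let $g_t$ and $\Phi$ be given by Theorem \ref{thm:deform}.

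Take a further Clifford generator $e'$. For an invariant metric $g'$ and an equivariant map $v\colon M\to\R[\Gamma]$, consider the operator over $\cA\rtimes\Gamma$
\[ T(g',v)=D_{g',\cW}+\Pi-\lambda e+B_{v(x)}e'. \]
The operator $T(g,0)$ is the image under $\beta$ of the product of $T$ with the Bott generator of $C_0(\R)$. So $\sfl(T(g,0))=\beta_*x$, where $x$ is the suspension of $\Ind(D)$. For general $v$ we have added a bounded potential, and the anticommutator of the Dirac operator with $B_{v(x)}e'$ has pointwise norm at most $\sqrt n\,|dv|_{g'}$.

Move $(g',v)$ first along $(g_t,0)$ and then along $(g_1,tR\Phi)$, for $0\le t\le1$. Apply the Weitzenb\"ock formula, Lemma \ref{lem:mono}, the bound $|d\lambda|_{g'}\le|d\lambda|_g$, Kato's inequality and Theorem \ref{thm:deform}. Along the whole path, and in every representation, we get
\[ \|(T(g',v)+se)\sigma\|^2\ge\int\Big((w_s-\epsilon/4)|\sigma|^2+|B_v\sigma|^2\Big)dV_{g'}. \]
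Thus the endpoints $s=\pm s_0$ stay invertible, and $\beta_*x=\sfl(T(g_1,R\Phi))$.

Over $(\cA/\cJ_R)\rtimes\Gamma$ we have $B_{R\Phi}^2\ge R^2/4$, so the last family is invertible for every $s$. Hence $\beta_*x$ maps to zero there, and Lemma \ref{lem:criterion} finishes the proof.
\end{proof}

\section{An invariant deformation of metrics}\label{sec:deform}

We now prove Theorem \ref{thm:deform}. Treat one component in each orbit, with its stabilizer, and divide by the finite kernel of the action. We may thus assume that $M$ is connected and the action is effective. We may also assume that $\Gamma$ is infinite, since otherwise a constant $\Phi$ works.

In this section $g_0$ is the given metric and $|\cdot|_0$ is its norm. Distances and the balls $B(\rho)$ about a base point refer to $g_0$. The letter $g$ denotes any invariant metric with $g\ge g_0$.

The aim is to replace a compactly supported function $f$ by a nearby function with small gradient. Its translates will define $\Phi$.

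\subsection{Stretching in one direction}

Where $du\ne0$, write $q=|du|$, $\nu=\nabla u/q$ and $a=\nabla_\nu\nu=\nabla^T\log q$. Here $\nabla^T$ is the gradient along the level sets of $u$, whose second fundamental form is $\mathrm{II}$.

\begin{lemma}\label{lem:rank}
Let $|V|\le1$, and define $g^t$ by $(g^t)^{-1}=g^{-1}-tV\otimes V$ for $0\le t\le\frac12$. Then
\[ \tfrac d{dt}S(g^t)=(\dv V)^2+2V(\dv V)+\tr(\nabla^tV)^2 . \]
If $V=P\nu$ and $\varrho=(1-tP^2)^{-1}$, then
\[ \tr(\nabla^tV)^2=\varrho^2\nu(P)^2+P^2|\mathrm{II}|^2+\varrho^2a(P^2)-\tfrac t2\varrho^3|\nabla^TP^2|^2 . \]
\end{lemma}

\begin{proof}
We have $\dot g^t=V^\flat\otimes V^\flat$, whose divergence is $(\dv V)V+\nabla^t_VV$. So the first formula follows from \eqref{eq:var} and \eqref{eq:bochner}. For $t=0$, the second follows from $\nabla V=dP\otimes\nu+P\nabla\nu$. The metric $g^t$ has the same normal line and the same metric on level sets as $g$. It multiplies $\nu$, $q$ and $\mathrm{II}$ by $\varrho^{-1/2}$, and $P$ by $\varrho^{1/2}$. Substitution gives the general case.
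\end{proof}

\subsection{The equation}

Choose $h\ge1$ such that, for $\rho\ge1$, each point lies in at most $e^{h\rho}$ translates of $B(\rho)$. Fix $\theta\in(0,1)$ with $18h\theta\le\epsilon^2/4$. For large $L$ put
\begin{gather*}
R=8L/\sqrt\theta,\qquad N=e^{h(R+2)},\qquad m=\lceil\log_2N\rceil,\qquad\sigma=2^{-m},\\
\alpha=2\pi^2m/L^2,\qquad A=10\alpha/\theta,\qquad\tau=576h/(\alpha\epsilon).
\end{gather*}
Since $m=O(L)$ and $\sigma\le1/N$, we can fix $L$ so large that the translates of $B(L)$ cover $M$ and
\begin{equation}\label{eq:loss}
nA+3\alpha\sigma^2N\tau\le\epsilon/2 .
\end{equation}
Let $\Lambda\ge1$, to be chosen later. Take smooth functions as follows.
\begin{itemize}
\item $f$ is supported in $B(5L)$, equals $3L$ on $B(L)$, and satisfies $|df|_0\le1$.
\item $\omega\ge1$ equals $1$ on $B(5L)$ and $\Lambda$ outside $B(R)$, and $|d\omega^{-1/2}|_0\le\sqrt\theta/(2L)$. Thus $|d\log\omega|^2\le\theta\omega/L^2$.
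\item $\zeta$ has values in $[0,1]$, is supported in $B(R+2)$, and equals $1$ on $B(R+1)$.
\end{itemize}
Below, $C_0$ denotes constants that depend only on the given data, $\epsilon$, $\theta$ and $L$. Constants $C$ may also depend on further cutoff functions. Neither kind depends on $g$ or $\Lambda$.

Fix a smooth odd function $\varpi\colon\R\to(-1,1)$ with $\varpi'>0$, with $\varpi(t)=t/2$ for $|t|\le1$, and with $\varpi(t)=1-(\log t)^{-1/2}$ for large $t$. Let $\varsigma$ be smooth and nondecreasing, equal to $\sigma$ on $[0,\theta]$ and to $1$ on $[2\theta,\infty)$. Define
\[ p(q)=\varsigma(q)\varpi(q/\theta),\qquad \ell=qp'/p,\qquad b=(p^2+\sigma^2)^{\frac{m-1}{2m}} . \]
Because $\sigma^{1/m}=\frac12$, the function $b$ is within a factor $2$ of $\sqrt{p^2+\sigma^2}$. The following facts are immediate:
\begin{equation}\label{eq:profile}
\begin{gathered}
b\ge\sigma,\qquad p\le2b,\qquad\theta p\le2bq,\qquad C_0^{-1}\log^{-3/2}(2+q)\le\ell\le C_0,\\
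2bp\le3\sigma^2\ \text{ if }q\le\theta,\qquad b\le5p\ \text{ if }q\ge\theta,\qquad p\ge\tfrac12\ \text{ if }q\ge2\theta .
\end{gathered}
\end{equation}
Finally, for $|s|<L$ put
\[ k(s)=\frac{4\pi m}L\tan\frac{\pi s}{2L},\qquad\text{so that}\qquad k'=\alpha+\frac{k^2}{8m}. \]

\begin{lemma}\label{lem:exist}
There is a smooth function $u$ on $B(R+3)$ with $|u-f|<L$ such that the smooth vector field $Y=p(q)\nu$ satisfies
\begin{equation}\label{eq:pde}
H:=\dv Y=\omega\,k(u-f)\,b .
\end{equation}
\end{lemma}

The proof is in the appendix. We will need no estimate for the derivatives of $u$ that is uniform in $g$. What matters is that $|Y|_0\le|Y|\le1$.

\subsection{Estimates}

Put $U=\nabla_YY+HY=p(\nu(p)+H)\nu+p^2a$, and
\[ \cG=H^2+2Y(H)+\tr(\nabla Y)^2,\qquad
\cE=\frac{\nu(p)^2+H^2}m+\ell p^2|a|^2+\alpha\omega bpq . \]
At critical points of $u$ we set $\nu(p)$ and $a$ equal to zero. There $Y=0$ and $\nabla Y$ is symmetric, and the pointwise inequalities below hold trivially.

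\begin{lemma}\label{lem:main}
We have $\cG\ge\frac14\cE-A|Y|_0^2-3\alpha\sigma^2$.
\end{lemma}

\begin{proof}
Lemma \ref{lem:rank} gives $\tr(\nabla Y)^2\ge\nu(p)^2+2\ell p^2|a|^2$. Differentiating \eqref{eq:pde},
\[ Y(H)=\omega k'b\,(pq-Y(f))+H\,Y(\log\omega)+\vartheta H\nu(p),\qquad
\vartheta=\frac pb\frac{db}{dp}\in\Big[0,1-\frac1m\Big]. \]
We estimate the resulting terms. First,
\[ H^2+2\vartheta H\nu(p)+\nu(p)^2\ge(H^2+\nu(p)^2)/m,\qquad 2\omega k'bpq\ge2\alpha\omega bpq. \]
Next, since $\theta p\le2bq$ and $\alpha\ge16m/L^2$,
\[ 2|H\,Y(\log\omega)|\le\frac{H^2}{4m}+\frac{4m\theta\omega p^2}{L^2}\le\frac{H^2}{4m}+\frac\alpha2\omega bpq . \]
Finally, $\omega=1$ on the support of $df$, and $|Y(f)|\le p\le2b$. So
\[ 2\omega k'b|Y(f)|\le\frac{H^2}{2m}+2\alpha b|Y(f)| . \]
If $q\le\theta$, the last term is at most $3\alpha\sigma^2$. If $q\ge\theta$, it is at most
\[ \frac\alpha2bpq+\frac{2\alpha b}{pq}Y(f)^2\le\frac\alpha2bpq+A|Y|_0^2 . \]
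Adding these inequalities proves the lemma.
\end{proof}

For a smooth function $\chi$ with values in $[0,1]$, put
\[ G_\chi=\tfrac1{16}\chi^4\cE+U(\chi^4). \]
This expression is linear in $\chi^4$.

\begin{lemma}\label{lem:cut}
Both $|U(\chi^4)|$ and $p^2|a(\chi^4)|$ are at most
\[ \tfrac1{16}\chi^4\cE+C_0\,p^2|d\chi|_0^2\log^{3/2}(2+|d\chi|_0). \]
\end{lemma}

\begin{proof}
Both are at most $4\chi^3|d\chi|_0\,p(|\nu(p)|+|H|+p|a|)$. By Young's inequality and the lower bound for $\ell$, this is at most
\[ \tfrac1{32}\chi^4\cE+C_0\chi^2|d\chi|_0^2\,p^2\log^{3/2}(2+q). \]
Let $q'=\chi^2q/(1+|d\chi|_0^2)$. Where $\chi>0$, we have $2+q\le(2+q')(1+|d\chi|_0^2)\chi^{-2}$. So for any $c>0$ there is a number $C(c)$, depending only on $c$, with
\[ \chi^2\log^{3/2}(2+q)\le c\chi^2q'+C(c)\log^{3/2}(2+|d\chi|_0). \]
Now use $\chi^2|d\chi|_0^2q'\le\chi^4q$ and $p^2q\le2\cE/\alpha$, and take $c$ small.
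\end{proof}

\begin{lemma}\label{lem:decay}
We have $\int_{\operatorname{supp}d\zeta}p^2\,d\m\le C_0/\Lambda$.
\end{lemma}

\begin{proof}
Fix a cutoff $\psi$ that equals $1$ on $\operatorname{supp}d\zeta$ and is supported in $B(R+3)\setminus B(R)$. There $f=0$ and $uH\ge\Lambda\alpha\sigma u^2$. So
\[ 0=\int\dv(\psi^2uY)\,d\m\ge\int\big(\psi^2pq+\Lambda\alpha\sigma\psi^2u^2-2|\psi u|\,|d\psi|_0\big)d\m . \]
Hence $\int\psi^2pq\,d\m\le C_0/\Lambda$. Finally, $p\le C_0q$.
\end{proof}

The next lemma records the gain coming from large gradients, in a form that differs from a divergence by a bounded function.

\begin{lemma}\label{lem:Q}
There is a measurable function $Q$ with
\[ \tfrac\alpha{64}(q-2\theta)_+\le Q\le\tfrac18\cE,\qquad\big|Q-\tfrac\alpha{32}\dv((u-f)Y)\big|\le C_0 . \]
\end{lemma}

\begin{proof}
For $q\ge2\theta$ we have $p\ge\frac12$ and $b\ge\frac14$, so $\frac\alpha{64}(q-2\theta)_+\le\frac18\cE$. Also
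\[ \dv((u-f)Y)=pq-Y(f)+(u-f)H,\qquad 0\le(u-f)H\le L|H|. \]
So $\frac\alpha{32}\dv((u-f)Y)$ lies between $\frac\alpha{64}(q-2\theta)_+-C_0$ and $\frac18\cE+C_0$. Let $Q$ be the nearest point to it in the required interval.
\end{proof}

Put $\widehat S(g)=S(g)-A\tr_{g_0}(g^{-1})$. Then $\widehat S\le S$ and $\widehat S(g_0)=S(g_0)-nA$.

\begin{proposition}\label{prop:step}
Let $\chi$ be supported in $B(R+2)$, and let $g^t$ be the stretch of $g$ along $V=\chi^2Y$. For $0\le t\le\delta\le1/C$,
\[ \widehat S(g^t)\ge\widehat S(g)+t\Big(G_\chi+\chi^4Q+\dv(Y(\chi^4)Y)-3\alpha\sigma^2\chi^4\Big)-C\delta^2 . \]
\end{proposition}

\begin{proof}
Expanding with the product rule,
\[ (\dv V)^2+2V(\dv V)+\tr(\nabla V)^2=\chi^4\cG+U(\chi^4)+\dv(Y(\chi^4)Y). \]
For $P=\chi^2p$ we have $\nabla^TP^2=2\chi^4\ell p^2a+p^2\nabla^T\chi^4$. Therefore $|\nabla^TP^2|^2\le C(\chi^4\cE+1)$, and Lemma \ref{lem:cut} gives $a(P^2)\ge-C(\chi^4\cE+1)$. Since $0\le\varrho^2-1\le6t$, Lemma \ref{lem:rank} gives
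\[ \tr(\nabla^tV)^2\ge\tr(\nabla V)^2-Ct(\chi^4\cE+1). \]
The derivative of $-A\tr_{g_0}(g^t)^{-1}$ is $A\chi^4|Y|_0^2$, which cancels the corresponding term in Lemma \ref{lem:main}. Of the gain $\frac14\chi^4\cE$, use one half for $\chi^4Q$, one quarter for $G_\chi$, and one quarter for the error $Ct\chi^4\cE$. Then integrate in $t$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:deform}}

We choose a small $\eta>0$, then a large $\Lambda$, then a small $\delta>0$. For a compactly supported function or vector field $z$, write $z^\Gamma$ for the sum of its translates. Write $\|\varphi\|_1^2=\int(|d\varphi|_0^2+\varphi^2)\,d\m$.

\medskip\noindent\textbf{Step One: patches.}
Let $r$ be the minimum of $\frac13$ and the distance to the singular set. That set is a locally finite union of submanifolds of codimension at least three, so Hardy's inequality gives
\begin{equation}\label{eq:hardy}
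\int r^{-2}\varphi^2\,d\m\le C_0\|\varphi\|_1^2 .
\end{equation}
The integral of $r^{-1}\log^{-3/4}(1/r)$ diverges at $0$. So there is an invariant smooth function $\xi$ with values in $[0,1]$ that vanishes near the singular set, equals $1$ where $r\ge\eta$, and satisfies
\[ |d\xi|_0\le\eta\,r^{-1}\log^{-3/4}(1/r). \]
For a free action, take $\xi=1$. Choose smooth functions $\chi_1,\dots,\chi_J\ge0$ with
\[ \sum_j\chi_j^4=(\zeta\xi)^4, \]
such that the support of each $\chi_j$ is disjoint from its other translates. Stretching along $(\chi_j^2Y)^\Gamma$ then gives an invariant metric, and Proposition \ref{prop:step} applies separately on each translate.

\medskip\noindent\textbf{Step Two: one step.}
Given $g$, solve \eqref{eq:pde}. By Lemma \ref{lem:cut}, there is a constant $C_1$, independent of $g$, with $G_{\chi_j}\ge-C_1/J$ for all $j$. Define
\[ E_j=\Big(\min(G_{\chi_j},C_1)+\chi_j^4Q+\dv(Y(\chi_j^4)Y)-3\alpha\sigma^2\chi_j^4\Big)^\Gamma . \]
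The stretch on patch $j$ for time $t\le\delta$ increases $\widehat S$ by at least $tE_j-C\delta^2$. By Lemma \ref{lem:Q},
\begin{equation}\label{eq:bounded}
E_j=\beta_j+\dv Z_j,\qquad|\beta_j|+|Z_j|_0\le C,
\end{equation}
for an invariant function $\beta_j$ and an invariant vector field $Z_j$.

If some $G_{\chi_j}$ exceeds $C_1$, the sum of the truncated terms is nonnegative. Otherwise that sum is $G_{\zeta\xi}$. Apply Lemma \ref{lem:cut} to $\zeta\xi$, using the bound on $d\xi$. We get
\begin{equation}\label{eq:mean}
\sum_jE_j\ge\frac\alpha{64}\big((\zeta\xi)^4(q-2\theta)_+\big)^\Gamma-3\alpha\sigma^2N-C_0(w+\eta^2r^{-2})+\dv Z',
\end{equation}
where $w=(p^21_{\operatorname{supp}d\zeta})^\Gamma$ and $|Z'|_0\le C_0(w+\eta r^{-1})$. Here $0\le w\le N$, and $\int w\,d\m\le C_0/\Lambda$ by Lemma \ref{lem:decay}.

\medskip\noindent\textbf{Step Three: balancing the errors.}
Take $\delta$ so that $I=J\tau/\delta$ is an integer. Starting at $g_0$, we perform $I$ steps. At step $i=0,\dots,I-1$ we solve \eqref{eq:pde} for the current metric, obtaining $u_i$ and $q_i$, and stretch for time $\delta$ on one patch $j_i$.

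We choose $j_i$ by greedy vector balancing. In the Hilbert space
\[ L^2(M/\Gamma)\oplus L^2(M/\Gamma;TM)\oplus\R^J, \]
defined using $g_0$ and $\m$, let $z_{ij}=(\beta_j,Z_j,\mathbf e_j)$ be the data of step $i$. Let $\bar z_i$ be their average over $j$. Put $y_0=0$ and $y_{i+1}=y_i+\delta(z_{ij_i}-\bar z_i)$, where $j_i$ is chosen so that
\[ \langle y_i,z_{ij_i}-\bar z_i\rangle\le0. \]
Such an index exists because these numbers sum to zero over $j$. By \eqref{eq:bounded},
\[ \|y_i\|^2\le Ci\delta^2\le C\delta . \]
The first two components of $y_i$ are also bounded pointwise by $C$. So they tend to zero in $L^{n+1}$ as $\delta\to0$, uniformly in $i$.

The third component shows that, for small $\delta$, each patch is used for total time at most $\tau+1$. A step on patch $j$ enlarges the metric by a factor at most $\exp(2\delta(\chi_j^4)^\Gamma)$. Thus every metric $g$ on the resulting path satisfies
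\begin{equation}\label{eq:equiv}
g_0\le g\le e^{2N(\tau+1)}g_0 .
\end{equation}
This bound does not depend on $\eta$, $\Lambda$ or $\delta$.

Now add up the steps, using \eqref{eq:mean}, \eqref{eq:loss} and $\delta/J=\tau/I$. A metric $g$ reached after $i$ complete steps, and possibly part of another, satisfies
\begin{equation}\label{eq:sum}
S(g)\ge S(g_0)-\frac\epsilon2+\frac{9h}\epsilon\cX_i+\mathrm{Err},\qquad
\cX_i=\frac1I\sum_{l<i}\big((\zeta\xi)^4(q_l-2\theta)_+\big)^\Gamma\ge0 .
\end{equation}
The term $\mathrm{Err}$ has the form $\beta+\dv Z$. It consists of the contribution of $y_i$, terms with $|\beta|+|Z|_0\le C\delta$, and $\tau/I$ times the sum over the steps of the last two terms in \eqref{eq:mean}.

Test $\mathrm{Err}$ against $\varphi^2$ and integrate the divergences by parts. The terms containing $\eta$ contribute at most $C_0\eta\|\varphi\|_1^2$, by \eqref{eq:hardy}. For all the others, $\beta$ and $Z$ are small in $L^{n+1}$, and H\"older's and Sobolev's inequalities apply. Consequently
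\begin{equation}\label{eq:err}
\Big|\int\mathrm{Err}\cdot\varphi^2\,d\m\Big|\le\epsilon'\|\varphi\|_1^2,
\end{equation}
where $\epsilon'$ is as small as we please once $\eta$, $\Lambda$ and $\delta$ are chosen in that order. By \eqref{eq:equiv}, the right side is then at most $\int(4|d\varphi|_g^2+\frac\epsilon4\varphi^2)\,d\m$. In view of \eqref{eq:form}, this proves the first inequality of the theorem along the whole path, which we reparametrize by $[0,1]$.

\medskip\noindent\textbf{Step Four: the map $\Phi$.}
Put
\[ u_*=f+\xi^4\Big(\frac1I\sum_iu_i-f\Big). \]
Then $|u_*-f|<L$. The metrics increase, so $|du_i|_{g_1}\le q_i$ for the final metric $g_1$. Also $1-\xi^4\le\eta/r$ and $|d\xi|_0\le\eta/r$. Hence on $B(5L)$,
\[ |du_*|_{g_1}\le\mathcal D:=2\theta+\cX_I+5L\eta/r, \]
and $\mathcal D$ is invariant.

The function $v=(u_*-L)_+$ is supported in $B(5L)$ and exceeds $L$ on $B(L)$. Let $v_\gamma(x)=v(\gamma^{-1}x)$ and $\rho=5hL$. At each point, at most $e^\rho$ of the $v_\gamma$ are nonzero, and at least one exceeds $L$. Define
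\[ \Phi=(v_\gamma^\rho)_{\gamma\in\Gamma}\Big/\Big(\sum_\gamma v_\gamma^{2\rho}\Big)^{1/2}. \]
This map is $C^1$ and equivariant, and locally it has only finitely many nonzero coordinates. By H\"older's inequality,
\[ |d\Phi|_{g_1}\le\rho\,\mathcal D\left(\frac{\sum v_\gamma^{2\rho-2}}{\sum v_\gamma^{2\rho}}\right)^{1/2}\le\frac{\rho\sqrt e}L\,\mathcal D\le9h\,\mathcal D . \]
By the choice of $\theta$,
\[ \epsilon^{-1}|d\Phi|_{g_1}\le\frac\epsilon4+\frac{9h}\epsilon\cX_I+C_0\eta/r . \]
By \eqref{eq:hardy}, the last term can be included in $\mathrm{Err}$ without affecting \eqref{eq:err}. The second inequality of the theorem now follows from \eqref{eq:sum} with $i=I$. \qed

\section{Diffeomorphisms and rho invariants}\label{sec:app}

Let $N$ be a closed spin manifold with a $\Gamma$-cover. Applying Theorem A to the cover of $N\times\R$ answers both open questions of \cite{XY14}.

\begin{corollary}
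For any two metrics $g_0,g_1$ of positive scalar curvature on $N$, the class $\Ind_\Gamma(g_0,g_1)$ lies in the image of the assembly map for $\Gamma$. In particular, so does $\Ind_\Gamma(g_0,(\Psi^{-1})^*g_0)$ for every diffeomorphism $\Psi$ of $N$.
\end{corollary}

Piazza and Schick \cite{PS} proved the next statement assuming that the maximal assembly map is bijective. We follow their bordism strategy, with Theorem A in place of surjectivity and \cite{MWXYZ} in place of injectivity.

\begin{corollary}\label{cor:rho}
Let $\Gamma$ be torsion-free, and let $N$ be odd-dimensional with positive scalar curvature. Then the Cheeger--Gromov invariant $\eta_{(2)}(\widetilde D)-\eta(D)$ vanishes. So does the Atiyah--Patodi--Singer invariant $\eta(D_{\pi_1})-\eta(D_{\pi_2})$, for any two unitary representations $\pi_1,\pi_2$ of $\Gamma$ of the same finite dimension.
\end{corollary}

\begin{proof}
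Let $\rho$ denote either invariant. Suppose that $W$ is a compact spin manifold over $B\Gamma$ whose boundary has positive scalar curvature. Attach a cylinder and let $x\in K_0(C^*\Gamma;\mathbb C)$ be the resulting index. By the Atiyah--Patodi--Singer theorem and its $L^2$ version, $-\rho(\partial W)/2$ is the difference of the values of two traces on $x$; see \cite{PS}. Since $\Gamma$ is torsion-free, these traces agree on the image of $\mu$, by the Atiyah--Singer theorem and Atiyah's $L^2$-index theorem. So Theorem A gives $\rho(\partial W)=0$.

Choose stably framed manifolds $A_i\to B\Gamma$ representing a basis of $H_*(B\Gamma;\mathbb Q)$. A positive multiple of $N$ is spin bordant over $B\Gamma$ to a finite union of products $A_i\times B_i$, where $\dim B_i$ is divisible by four and the map to $B\Gamma$ factors through $A_i$. All higher $\widehat A$-genera of $N$ vanish by \cite[Theorem 1.1]{MWXYZ}, so $\widehat A(B_i)=0$. By \cite[Corollary B]{GL80}, after passing to a further multiple we may assume that each $B_i$ has positive scalar curvature.

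Shrinking $B_i$ gives a product metric of positive scalar curvature on $A_i\times B_i$. Each of its eta invariants is the corresponding eta invariant of $A_i$ times $\widehat A(B_i)$, and so is zero. The first paragraph now gives $\rho(N)=0$.
\end{proof}

\appendix
\section{Solvability of the equation}

\begin{proof}[Proof of Lemma \ref{lem:exist}]
Embed $B(R+3)$ in a closed manifold, by doubling a larger smooth domain. Extend $g$ and $\m$ arbitrarily, and extend $f$ by $0$ and $\omega$ by $\Lambda$. We use the continuity method with $tf$ in place of $f$, for $0\le t\le1$. In this proof, constants may depend on $g$ and $\Lambda$, but not on $t$.

For $t=0$, the function $u=0$ is a solution. The equation is elliptic because $p'>0$. Its linearization has zero-order coefficient $-\omega k'b<0$, so it is invertible. It remains to prove a priori estimates.

At a maximum of $u-tf$ we have $du=t\,df$ and $\nabla^2u\le t\nabla^2f$. By ellipticity, $H\le C$ there. Since $\omega b\ge\sigma$, this bounds $k(u-tf)$ from above. The same argument at a minimum gives a lower bound. So $u-tf$ stays in a compact subinterval of $(-L,L)$, and $H$ is bounded.

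Consider a positive maximum of $q$. Near it,
\[ \nabla_YY=pp'\nu(q)\nu+(p^2/q)\nabla^Tq \]
is a positive definite endomorphism applied to $\nabla q$. So $\dv(\nabla_YY)\le0$ at that point. Since $\tr(\nabla Y)^2\ge0$ and $|Y|\le1$, identity \eqref{eq:bochner} gives $Y(H)\le C$ there. But $dq=0$ at that point, so
\[ Y(H)=\omega k'bp\,(q-t\nu(f))+H\,Y(\log\omega). \]
If $q\ge2$, the right side is at least $\frac12\alpha\sigma(q-1)-C$. Hence $q$ is bounded.

The equation is now uniformly elliptic. The H\"older estimate for the gradient and the Schauder estimates \cite[Chapters 13 and 6]{GT} bound all derivatives of $u$.
\end{proof}

\end{document}
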